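\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ic}{\mathrm{IC}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hvan}{H^{\mathsf{van}}_{\bT_0}}

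\begin{document}

\title{Vanishing cycles on instanton moduli spaces and vacuum modules of $W$-algebras at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chuang, Creutzig, Diaconescu and Soibelman realized the vacuum module of the $W$-algebra of $\mathfrak{gl}_r$ at generic level on the localized homology of the Hilbert scheme of a nonreduced plane. This realization is extended to every level and to every simply laced Lie algebra. A principal nilpotent element defines a potential on the Uhlenbeck space, and its equivariant vanishing cycle cohomology is shown to be the vacuum module over the polynomial ring of equivariant parameters. At each noncritical level, forgetting compact supports yields the simple $W$-algebra. The proof combines a purity theorem with the Gindikin-Karpelevich and Casselman-Shalika formulas.
\end{abstract}

\tableofcontents

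\section{Introduction}

The AGT correspondence \cite{AGT} identifies the equivariant cohomology of instanton moduli spaces with Verma modules over $W$-algebras. For $\mathfrak{gl}_r$ this is a theorem of Schiffmann and Vasserot \cite{SV} and of Maulik and Okounkov \cite{MO}. Braverman, Finkelberg and Nakajima \cite{BFN} proved it for all simply laced groups, and without equivariant localization.

The vacuum module, which is the $W$-algebra itself, was realized geometrically by Chuang, Creutzig, Diaconescu and Soibelman \cite{CCDS}. Let $Hilb(r,n)$ be the Hilbert scheme of $n$ points on the divisor $z_3^r=0$ in $\IA^3$. The Calabi-Yau torus $\bT_0=(\IC^\times)^2$ acts on $\IA^3$ by $(t_1,t_2,t_1^{-1}t_2^{-1})$. Set $R_0=H^*(B\bT_0)=\IC[x,y]$ and $K_0=\IC(x,y)$. By \cite[Thms. 1.1, 1.2]{CCDS}, the localized Borel-Moore homology
\[
\bV^{(r)}_{K_0}=\bigoplus_{n\geq0}H^{\bT_0}(Hilb(r,n))\otimes_{R_0}K_0
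\]
carries an action of the degenerate DAHA $\mathbf{SH}^{(r)}_{K_0}$ and is the vacuum module of $W_\kappa(\mathfrak{gl}_r)$, with $\kappa=-y/x$. Here and below $W_\kappa(\fg)$ is the universal principal $W$-algebra at level $\kappa-h$, where $h$ is the Coxeter number. That proof uses a basis of fixed points and a quiver. Accordingly the level is generic and the Lie algebra is of type $A$.

Several later developments concern the vanishing cycle version of this result. Butson and Rap\v{c}\'ak \cite{BR} attach framed quivers with potential to toric divisors, and Butson \cite{Bu} conjectures that their localized cohomology yields vacuum modules. Varagnolo and Vasserot \cite{VV} construct convolution actions on the critical cohomology of quiver varieties. Cao, Okounkov, Zhou and Zhou \cite{COZZ} construct Yangian actions for general symmetric quivers with potential. They also prove, under general hypotheses, that the modules are cogenerated by the vacuum, and that they are irreducible when the fixed critical locus is proper. All these works use a quiver presentation.

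The purpose of this paper is to remove both the localization and the restriction to type $A$. The relevant algebra is the form $W_{R_0}(\fg)$ over $R_0$ introduced in \cite{BFN} and recalled in Section \ref{Wsect}. Its fiber at any point $(x,y)\in\IC^2$ with $x\neq0$ is $W_{-y/x}(\fg)$.

\subsection{The Hilbert scheme without localization}

Let $A_r$ be the lower triangular nilpotent Jordan block of size $r$. Consider tuples $B_1,B_2,B_3\in{\rm End}(\IC^n)$, $I:\IC^r\to\IC^n$, $J:\IC^n\to\IC^r$ such that the image of $I$ generates $\IC^n$. On their smooth moduli space, let $\CQ(r,n)$ be the critical locus of
\[
\mathcal W=\Tr\big(B_3([B_1,B_2]+IJ)-IA_rJ\big),
\]
and let $\varphi$ be the perverse sheaf of vanishing cycles. By \cite[Sect. 3]{CCDS}, $Hilb(r,n)$ is the locus $J=0$ in $\CQ(r,n)$. Let $Hilb_0(r,n)$ parametrize subschemes supported at the origin. For a closed invariant subset $i_Z:Z\hookrightarrow\CQ(r,n)$, its Borel-Moore homology with coefficients in $\varphi$ is
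\[
\Hvan(Z)=H^*_{\bT_0}(Z,i_Z^!\varphi).
\]

\begin{theo}\label{thmA}
Let $r\geq2$.

$(i)$ The $R_0$-module $\bigoplus_n\Hvan(Hilb_0(r,n))\simeq\bigoplus_nH^*_{\bT_0,c}(\CQ(r,n),\varphi)$ is free. It is a quotient of the $W_{R_0}(\mathfrak{gl}_r)$-module formed by the compactly supported cohomology of the moduli spaces of rank $r$ framed sheaves on $\IP^2$, and this quotient is the vacuum module.

$(ii)$ The map $\Hvan(Hilb_0(r,n))\to\Hvan(Hilb(r,n))$ is an isomorphism after inverting $xy$. Hence $\bigoplus_n\Hvan(Hilb(r,n))$ specializes to the vacuum module of $W_\kappa(\mathfrak{gl}_r)$ for every $\kappa\in\IC^\times$.

$(iii)$ After inverting $xy$, Hecke correspondences act on $\bigoplus_n\Hvan(Z(r,n))$ for $Z=Hilb_0,\ Hilb,\ \CQ$. Over $K_0$ these three spaces are $\mathbf{SH}^{(r)}_{K_0}$-modules, naturally isomorphic to $\bV^{(r)}_{K_0}$.
\end{theo}

Part $(iii)$ shows that the generic fiber of $(i)$ is the space studied in \cite{CCDS}, and it contains Conjecture 1.3 of that paper. Hecke actions of this kind are already constructed in \cite{VV,COZZ}, and no novelty is claimed for their existence.

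\subsection{Simply laced groups}

Let $G$ be a simply connected almost simple group of type $ADE$, with Lie algebra $\fg$ and fundamental degrees $d_1,\ldots,d_\ell$. Let $\CU_n$ be the Uhlenbeck space of framed $G$-instantons of charge $n$, and $\ic_n$ its intersection complex, normalized to be perverse. Changing the framing has a moment map $\mu:\CU_n\to\fg$. For a principal nilpotent element $e$ set
\[
w=(e,\mu):\CU_n\to\IC.
\]
The torus $\bT_0$ acts by scaling the plane and changing the framing by $\rho^\vee(t_1t_2)$, and this action preserves $w$. Define
\[
\bM=\bigoplus_nH^*_{\bT_0,c}(\CU_n,\ic_n),\qquad
\bV=\bigoplus_nH^*_{\bT_0,c}(\CU_n,\varphi_w\ic_n).
\]
Let $\bM^\vee,\bV^\vee$ be the same sums without compact supports. All four are bigraded by $n$ and by cohomological degree. There are natural maps, defined in Section \ref{conic},
\begin{equation}\label{chain}
\bM\xrightarrow{\ a\ }\bV\xrightarrow{\ b\ }\bV^\vee\xrightarrow{\ c\ }\bM^\vee .
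\end{equation}
By \cite{BFN}, $\bM$ is a Verma module over $W_{R_0}(\fg)$. The main result is the following.

\begin{theo}\label{thmB}
$(i)$ The $R_0$-module $\bV$ is free, the map $a$ is surjective, and its kernel is a $W_{R_0}(\fg)$-submodule. With the induced action, $\bV$ is isomorphic to the vacuum module $W_{R_0}(\fg)$, compatibly with both gradings. In particular it specializes to $W_\kappa(\fg)$ for every $\kappa\in\IC$, including the critical value $\kappa=0$.

$(ii)$ At every point $(x,y)\in\IC^2$ with $xy\neq0$, the image of the specialization of $b$ is the simple quotient of $W_{-y/x}(\fg)$.
\end{theo}

For example, part $(ii)$ realizes the vacuum modules of all $ADE$ minimal models. Most of the work goes into the following computation.

\begin{theo}\label{thmC}
The cohomology $H^*_c(\CU_n,\varphi_w\ic_n)$ vanishes in odd degrees, and
\[
\sum_{n,j}q^nL^j\dim H^{2j}_c(\CU_n,\varphi_w\ic_n)=\prod_{i=1}^\ell\prod_{m\geq d_i}\frac1{1-q^mL^{d_i}}~.
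\]
\end{theo}

Section \ref{Usect} shows that $\bT_0$ contracts the support of the vanishing cycles, although in general it does not contract $\CU_n$. Section \ref{puresect} deduces purity and reduces Theorem \ref{thmC} to an exponential sum, which is evaluated in Section \ref{sumsect}. The relation between point counts of framed bundles and Gindikin-Karpelevich integrals is taken from Braverman, Finkelberg and Kazhdan \cite{BFK}. Theorem \ref{thmB} then follows in Section \ref{Wsect} from a comparison of bigraded characters, a device also used in \cite{BFN} for Verma modules. Section \ref{hilbsect} proves Theorem \ref{thmA}.

\subsection{Further remarks and open directions}

Vanishing cycles are needed in Theorem \ref{thmA}. The variety underlying $Hilb_0(2,2)$ is $\IP^2$, whose ordinary equivariant homology has generators in three different degrees. The corresponding part of the vacuum module has generators of degrees $2,4,4$.

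Freeness does not extend to the other toric divisors $D=\{f=0\}$, $f=z_1^{r_1}z_2^{r_2}z_3^{r_3}$, considered in \cite{RSYZ,CCDS}. For one point the natural potential is $Jf$ on $\IA^4$, and dimensional reduction gives $H^*_{\bT_0,c}(D)$ up to a shift. This module has rank one. If it were free, $H^*_c(D)$ would be one dimensional, whereas $\dim H^4_c(D)$ is the number of components of $D$. The localized problem for such divisors is not treated here, nor are groups which are not simply laced.

\section{The potential on Uhlenbeck spaces}\label{Usect}

This section defines $w$ and locates its vanishing cycles. Fix a maximal torus $T\subset G$, simple root vectors $e_i$, and the invariant form for which roots have square length $2$. Take $e=\sum e_i$. The height $\hgt\alpha=\langle\alpha,\rho^\vee\rangle$ of a root is taken with its sign.

\subsection{Uhlenbeck spaces}

Let $Y=\IP^1\times\IP^1$, with coordinates $z_1,z_2$, and let $\Delta=Y\setminus\IA^2$. Let $\CB_n$ be the moduli space of $G$-bundles on $Y$ with instanton number $n$ and a trivialization along $\Delta$. It is isomorphic to the moduli space of framed bundles on $\IP^2$. The following facts will be used.

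\begin{itemize}
\item[$(U.1)$] $\CB_n$ is smooth of dimension $2hn$. It is open and dense in the irreducible affine variety $\CU_n=\bigsqcup_j\CB_{n-j}\times S^j\IA^2$ \cite[Thm. 7.2]{BFG}.
\item[$(U.2)$] A faithful representation $V_\infty$ of $G$ embeds $\CU_n$ equivariantly as a closed subvariety of an affine ADHM quotient $\{[B_1,B_2]+IJ=0\}/\!/GL$ with framing space $V_\infty$. A point $(E,Z)$ maps to the direct sum of the ADHM datum of the associated vector bundle and a datum with $I=J=0$ \cite[Sects. 5--7]{BFG}.
\item[$(U.3)$] The cohomology sheaves of $\ic_n$ are locally constant on the strata $\CB_{n-j}\times S_\nu\IA^2$, where $S_\nu\IA^2\subset S^j\IA^2$ consists of cycles with multiplicities $\nu$. Factorization gives an \'etale map to $\CU_n$ from the open subset of $\CU_{n-j}\times\CU_j$ where the two factorization divisors in $\IA^1$ are disjoint. This subset meets each such stratum densely, and the map restricts there to the inclusion of the stratum \cite[Prop. 6.5, Sect. 7]{BFG}.
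\item[$(U.4)$] $H^*_c(\CU_n,\ic_n)$ vanishes in odd degrees, and by \cite[Thm. 7.10]{BFG}, \cite[Ch. 8]{BFN},
\[
\sum_{n,j}q^nL^j\dim H^{2j}_c(\CU_n,\ic_n)=\prod_{i=1}^\ell\prod_{m\geq1}\frac1{1-q^mL^{d_i}}~.
\]
\end{itemize}

A framed bundle $E$ is trivial on the lines $z_2={\rm const}$ near $z_2=\infty$. Hence it has a unique trivialization $\tau_1$ extending the framing on $Y_1=\IP^1\times V_2$, where $V_2$ is a small affine neighborhood of $\infty$. In the same way one obtains $\tau_2$ on $Y_2=V_1\times\IP^1$. The transition function $k=\tau_1\tau_2^{-1}:V_1\times V_2\to G$ equals $1$ on $\Delta$. In the representation $V_\infty$ it is
\begin{equation}\label{transition}
k=1+\sum_{i,j\geq1}k_{ij}z_1^{-i}z_2^{-j}=1+J(z_2-B_2)^{-1}(z_1-B_1)^{-1}I.
\end{equation}
Indeed, take the monad with differentials $(B_1-z_1,B_2-z_2,J)^t$ and $(z_2-B_2,B_1-z_1,I)$. The two frames are $((B_2-z_2)^{-1}I,0,1)^t$ and $(0,-(B_1-z_1)^{-1}I,1)^t$. Comparing them modulo the image of the first differential gives \eqref{transition}.

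Thus $k_{ij}=JB_2^{j-1}B_1^{i-1}I$ is regular on $\CU_n$, and its value at $(E,Z)$ depends only on $E$. The coordinate ring of $\CU_n$ is generated by the entries of the $k_{ij}$ and by the traces $\Tr(B_1^iB_2^j)$. To see this, reorder the usual generators of the ring of invariants by means of the ADHM relation.

The torus $\bT=(\IC^\times)^2\times T/Z(G)$ acts by
\begin{equation}\label{weights}
k_{ij}\mapsto t_1^it_2^j\,{\rm Ad}_g(k_{ij}),\qquad \Tr(B_1^iB_2^j)\mapsto t_1^it_2^j\Tr(B_1^iB_2^j).
\end{equation}
In particular the dilations $(t,t,1)$ contract $\CU_n$ to a vertex $o$. Set
\[
\mu=k_{11}\in\fg,\qquad w=(e,\mu).
\]
Then $w$ has weight one under $(t,1,1)$. It is invariant under $\bT_0$, embedded as $\{(t_1,t_2,\rho^\vee(t_1t_2))\}$.

\subsection{The moment map}

Let $\xi$ be the vector field on $\CU_n$ generated by $e$. The next lemma is the standard fact that $\mu$ is a moment map.

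\begin{lemm}\label{moment}
There is a nondegenerate algebraic bilinear form $\omega$ on the tangent bundle of $\CB_n$ such that $dw=\omega(\xi,\cdot)$.
\end{lemm}

{\it Proof}. Put $\mathcal A={\rm ad}(E)$. The tangent space at $E$ is $H^1(Y,\mathcal A(-\Delta))$. The form $dz_1\wedge dz_2$ identifies $K_Y$ with $\CO(-2\Delta)$, so Serre duality gives a nondegenerate form $\omega$ on this space.

The sheaf $\mathcal A(-\Delta)$ has no cohomology on $Y_1$ or on $Y_2$. Hence a tangent vector, viewed as a torsor under this sheaf, has unique sections $s_1,s_2$ over $Y_1,Y_2$. They are the deformations of $\tau_1,\tau_2$. Up to a fixed sign, the variation of $\mu$ is therefore the value of $s_1-s_2$ in the fiber of $\mathcal A(-\Delta)$ at the node of $\Delta$.

The sheaf $\mathcal A(-\Delta)$ also has no cohomology on either component of $\Delta$. So this fiber is $H^1(\Delta,\mathcal A(-\Delta)|_\Delta)$, and $d\mu$ is the restriction map
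\[
H^1(Y,\mathcal A(-\Delta))\to H^1(\Delta,\mathcal A(-\Delta)|_\Delta)\simeq\fg.
\]
Its Serre dual is the connecting map $\fg=H^0(\Delta,\mathcal A|_\Delta)\to H^1(Y,\mathcal A(-\Delta))$, which is the infinitesimal change of framing. The claim follows after rescaling $\omega$ by a constant. \hfill$\Box$

\subsection{The support of the vanishing cycles}

\begin{prop}\label{support}
The support of $\varphi_w\ic_n$ is pointwise fixed by $\exp(\IC e)$.
\end{prop}

{\it Proof}. Let $\widetilde\CU\to\CU_n$ be the normalization. This finite map takes $\ic_{\widetilde\CU}$ to $\ic_n$, and finite pushforward commutes with $\varphi_w$. It is therefore enough to show that $\varphi_w\ic_{\widetilde\CU}$ vanishes at any point $u\in w^{-1}(0)$ whose image in $\CU_n$ is not fixed.

There is a regular function $f$ on $\CU_n$ with $(\xi f)(u)\neq0$. Define a vector field $\eta$ on $\CB_n$ by $\omega(\cdot,\eta)=df$. By $(U.1)$ the complement of $\CB_n$ has codimension at least $2h-2\geq2$. Hence $\eta$ is a derivation of $\IC[\CB_n]=\IC[\widetilde\CU]$. Lemma \ref{moment} gives $\eta w=\xi f$, which is nonzero at $u$.

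The local holomorphic flow of $\eta/(\eta w)$ identifies a neighborhood of $u$ with a product, in such a way that $w$ is the projection to a disc. The intersection complex is then constant along the disc, and it has no vanishing cycles. \hfill$\Box$

Put $t=z_2^{-1}$ and let $\CK$ be the kernel of $G[[t]]\to G$, so that $k$ is a $\CK$-valued function of $z_1$. Write $(\alpha,m)$ for the affine root of $\fg_\alpha t^m$, allowing $\alpha=0$ for imaginary roots. For rational $s\in(0,1]$ set
\[
\deg_s(\alpha,m)=m+s\hgt\alpha .
\]
Let $\CK^s_{\geq0}=\CK^s_0\ltimes\CK^s_{>0}$ be the closed subgroups of $\CK$ spanned by its roots of nonnegative, zero and positive degree. Let $\CB_n^+\subset\CB_n$ be the closed subset where $k$ takes values in $\CK^1_{\geq0}$.

\begin{coro}\label{attract}
$(i)$ The cocharacter $\lambda_{11}(\tau)=(\tau,\tau)$ of $\bT_0$ contracts the support of $\varphi_w\ic_n$ to $o$.

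$(ii)$ The attracting set of the cocharacter $\lambda_{01}(\tau)=(1,\tau)$ of $\bT_0$ is $\bigsqcup_j\CB^+_{n-j}\times S^j\IA^2$. It contains the support of $\varphi_w\ic_n$.
\end{coro}

{\it Proof}. On the support every $k_{ij}$ commutes with $e$, by Proposition \ref{support}. By $\mathfrak{sl}_2$ theory its $\rho^\vee$-weights are then nonnegative. Both statements about the support now follow from \eqref{weights}. The traces have nonnegative weights under $\lambda_{01}$. So a point has a limit if and only if $k$ does, that is, if and only if $k$ takes values in $\CK^1_{\geq0}$. \hfill$\Box$

\section{Purity}\label{puresect}

The goal of this section is to express the Betti numbers in Theorem \ref{thmC} through weight polynomials of varieties. Write $X=\CU_n$, and regard $\ic_n$ as a Hodge module \cite{Sa} of weight zero by means of the Tate twist $(hn)$. For a graded mixed Hodge structure $H$ set
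\[
P(H)=\sum_{i,j}(-1)^iL^{j/2}\dim{\rm gr}^W_jH^i.
\]
Write $P(Z,\CF)=P(H^*_c(Z,\CF))$, and $P(Z)$ for constant coefficients.

\subsection{Conic complexes}\label{conic}

Let $\iota:w^{-1}(0)\to X$ be the inclusion. The convention for vanishing cycles is
\[
\varphi_w=\iota^*R\Gamma_{\{{\rm Re}\,w\geq0\}}.
\]
This functor preserves perversity and commutes with Verdier duality. There are natural maps $\iota^!\to\varphi_w\to\iota^*$ whose composition is the canonical one.

Let $i$ be the inclusion of $o$. If a complex $\CF$ is constant along the orbits of positive real dilations, then
\begin{equation}\label{contraction}
H^*(X,\CF)=H^*(i^*\CF),\qquad H^*_c(X,\CF)=H^*(i^!\CF),
\end{equation}
and likewise equivariantly \cite[Prop. 3.7.5]{KS}. The maps \eqref{chain} are those induced by
\[
i^!\ic_n\to i^!\varphi_w\ic_n\to i^*\varphi_w\ic_n\to i^*\ic_n .
\]
By naturality, $b$ and $\theta=cba$ are the maps which forget compact supports.

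For a $\bT$-equivariant complex $\CF$ of mixed Hodge modules on $X$, let $\Lambda(\CF)$ be the cohomology of the vanishing cycles of $w_!\CF$ at $0\in\IA^1$.

\begin{lemm}\label{global}
There is an isomorphism of graded vector spaces $\Lambda(\CF)\simeq H^*_c(X,\varphi_w\CF)$. The monodromy on $\Lambda(\CF)$ is trivial, and
\[
P(\Lambda(\CF))=P(w^{-1}(0),\CF)-P(w^{-1}(1),\CF).
\]
\end{lemm}

{\it Proof}. By duality, the first claim is equivalent to its analogue for $w_*$ and $H^*$. Apply \eqref{contraction} on the three cones $X$, $w^{-1}(0)$ and $\IA^1$. It shows that both sides of this analogue equal $H^*(X,R\Gamma_{\{{\rm Re}\,w\geq0\}}\CF)$.

The subgroup $(t,1,1)$ scales $w$ with weight one, so $w_!\CF$ is equivariant for the standard action on $\IA^1$. Hence its monodromy is trivial, and its nearby cycles are its stalk at $1$. The formula follows from the triangle relating vanishing cycles, the stalk at $0$ and nearby cycles. \hfill$\Box$

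\subsection{Hyperbolic restriction}

For a cocharacter $\lambda$ of $\bT_0$ let $j:X^+\to X$ be the closed embedding of the attracting set, and $p:X^+\to X^\lambda$ the limit map. Two properties of $\Phi=p_!j^*$ on equivariant complexes are needed. It preserves purity \cite[Thm. 8]{Br}. Since $w$ is invariant, it also commutes with nearby and vanishing cycles for $w$; see \cite[Sect. 3]{Ri} and \cite[Sect. 5]{Na}.

\begin{lemm}\label{restrict}
If $X^+$ contains the support of $\varphi_w\ic_n$, then there are isomorphisms of mixed Hodge structures $\Lambda(\ic_n)\simeq\Lambda(j_*j^*\ic_n)\simeq\Lambda(\Phi\ic_n)$.
\end{lemm}

{\it Proof}. Let $\CF$ be the extension by zero of $\ic_n|_{X\setminus X^+}$. By hypothesis $\varphi_w\CF$ is supported on $X^+$. Hence
\[
H^*_c(X,\varphi_w\CF)=H^*_c(X^\lambda,\Phi\varphi_w\CF)=H^*_c(X^\lambda,\varphi_w\Phi\CF)=0,
\]
because $\Phi\CF=0$. By Lemma \ref{global}, $\Lambda(\CF)=0$, which gives the first isomorphism. The second holds because $w\circ p=w$ on $X^+$. \hfill$\Box$

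\begin{prop}\label{pure}
The degree $m$ part of $\Lambda(\ic_n)$ is pure of weight $m$.
\end{prop}

{\it Proof}. Take $\lambda=\lambda_{11}$ and $\CG=\Phi\ic_n$. The complex $\CG$ is pure of weight zero. By Corollary \ref{attract}.$i$, the complex $\varphi_w\CG=\Phi\varphi_w\ic_n$ is supported at $o$. Moreover $\Lambda(\ic_n)\simeq\Lambda(\CG)$ by Lemma \ref{restrict}.

Factor $w|_{X^\lambda}$ as an open embedding $u$ followed by a proper map $\bar w$. Then $\Lambda(\CG)$ is the cohomology of $\varphi_{\bar w}u_!\CG$. This complex is supported on the disjoint union of $o$ and the boundary. Thus $H^*((\varphi_w\CG)_o)$ is a direct summand of $\Lambda(\CG)$, compatibly with Hodge structures and monodromy. By Lemma \ref{global} the two spaces have the same dimension. So they coincide, and the monodromy on $H^*((\varphi_w\CG)_o)$ is trivial.

Finally, $\CG$ is a sum of complexes $\CG_m[-m]$, with $\CG_m$ a pure Hodge module of weight $m$. The weight filtration on the unipotent vanishing cycles of $\CG_m$ is the monodromy filtration centered at $m$ \cite{Sa}. As the monodromy is trivial, they are pure of weight $m$. \hfill$\Box$

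\subsection{Reduction to framed bundles}

Define
\begin{align*}
\mathsf B&=\sum_nq^nL^{-hn}P(\CB_n),\\
\mathsf B_w&=\sum_nq^nL^{-hn}\big(P(\CB_n^+\cap w^{-1}(0))-P(\CB_n^+\cap w^{-1}(1))\big).
\end{align*}

\begin{prop}\label{reduce}
One has
\[
\sum_{n,m}q^n(-1)^mL^{m/2}\dim H^m_c(\CU_n,\varphi_w\ic_n)=\frac{\mathsf B_w}{\mathsf B}\,\prod_{i=1}^\ell\prod_{m\geq1}\frac1{1-q^mL^{d_i}}~.
\]
\end{prop}

{\it Proof}. On a stratum $\CB_{n-j}\times S_\nu\IA^2$, the cohomology sheaves of $\ic_n$ and of $\ic_{n-j}\boxtimes\ic_j$ are variations of mixed Hodge structure. By $(U.3)$ they agree on a dense open subset. Since the stratum is smooth, they agree everywhere. So for every closed subset $Z\subset\CB_{n-j}$,
\begin{equation}\label{factor}
P(Z\times S^j\IA^2,\ic_n)=L^{-h(n-j)}P(Z)\,P(S^j\IA^2,\ic_j).
\end{equation}
Put $\mathsf S=\sum_jq^jP(S^j\IA^2,\ic_j)$. The space $H^*_c(\CU_n,\ic_n)$ is pure, since \eqref{contraction} bounds its weights from both sides. Thus \eqref{factor} shows that the product in $(U.4)$ equals $\mathsf B\mathsf S$.

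By Lemma \ref{global} and Proposition \ref{pure}, the left side of the claimed identity is $\sum_nq^nP(\Lambda(\ic_n))$. Compute it by Lemma \ref{restrict} for $\lambda_{01}$, followed by Lemma \ref{global}. Since $w(E,Z)=w(E)$, Corollary \ref{attract}.$ii$ and \eqref{factor} give $\mathsf B_w\mathsf S$. \hfill$\Box$

\section{Exponential sums over framed bundles}\label{sumsect}

This section computes $\mathsf B_w/\mathsf B$ by counting points. The Chevalley form of $G$ defines $\CB_n$, $\CB_n^+$ and $w$ over a finite field $\IF$ with $Q$ elements. Each coefficient of $q$ is only needed in large characteristic. Fix a nontrivial character $\psi:\IF\to\IC^\times$.

\subsection{Euler products}

Let $\Gr$ be the thick affine Grassmannian. It is the separated scheme classifying $G$-bundles on $\IP^1$ with a trivialization on the formal disc at $t=0$. The following facts are standard; see \cite[Sects. 2, 3]{BFG}, \cite{BFK} and \cite{Fa}.

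The group $G((t))$ acts on $\Gr$, and the base point has stabilizer $G[t^{-1}]$. The orbit map at the base point embeds $\CK$ as an open subscheme, the big cell. The level one line bundle $\mathcal L$ is equivariant for a central extension of $G((t))$, and it has a $\CK$-invariant section $\vartheta$ whose nonvanishing locus is the big cell. The rule $E\mapsto(z_1\mapsto k(z_1,\cdot))$ identifies $\CB_n$ with the space of maps $\IP^1\to\Gr$ of $\mathcal L$-degree $n$ which send $\infty$ to the base point.

Let $\widetilde\Gr$ be the complement of the zero section in $\mathcal L^{-1}$. Let $v$ be its point above the base point with $\vartheta(v)=1$.

For a closed point $\mathfrak p$ of ${\rm Spec}\,\IF[z_1]$ let $F$ be the completed local field, $\CO$ its ring of integers and $\varpi$ a uniformizer. Put $Q_{\mathfrak p}=Q^{\deg\mathfrak p}$ and $u=(qQ^{-h})^{\deg\mathfrak p}$. For an $F$-point $g$ of the central extension set
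\[
\phi(g)=\begin{cases}u^j&\text{if }\varpi^jgv\in\widetilde\Gr(\CO),\\ 0&\text{if there is no such }j\in\IZ.\end{cases}
\]
This function is left invariant under $\CO$-points. Evaluating $\vartheta$ shows that $j\geq0$ for $g\in\CK(F)$, with equality exactly on $\CK(\CO)$.

Let $\chi:\CK\to\mathbb G_a$ be the homomorphism which pairs the coefficient of $t$ with $e$. For $k\in\CK(F)$ put
\[
\psi_{\mathfrak p}(k)=\psi\big(\Tr\,{\rm Res}_{\mathfrak p}\,\chi(k)\,dz_1\big),
\]
where the trace is taken from the residue field to $\IF$. For $\CK'$ equal to $\CK$, $\CK^s_{\geq0}$ or $\CK^s_{>0}$, define
\[
Z_{\mathfrak p}(\CK')=\sum_{k\in\CK'(\CO)\backslash\CK'(F)}\phi(k),\qquad
Z^\psi_{\mathfrak p}(\CK')=\sum_{k\in\CK'(\CO)\backslash\CK'(F)}\phi(k)\psi_{\mathfrak p}(k).
\]

\begin{lemm}\label{euler}
These sums have finitely many terms in each degree in $u$, and
\begin{align*}
\sum_nq^nQ^{-hn}|\CB_n(\IF)|&=\prod_{\mathfrak p}Z_{\mathfrak p}(\CK),\\
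\sum_nq^nQ^{-hn}\sum_{E\in\CB_n^+(\IF)}\psi(w(E))&=\prod_{\mathfrak p}Z^\psi_{\mathfrak p}(\CK^1_{\geq0}).
\end{align*}
\end{lemm}

{\it Proof}. Let $S$ be a finite set of closed points of $\IA^1$. The natural map
\[
\{k:\IP^1\setminus S\to\CK'\mid k(\infty)=1\}\longrightarrow\prod_{\mathfrak p\in S}\CK'(\CO_{\mathfrak p})\backslash\CK'(F_{\mathfrak p})
\]
is bijective. For $\mathbb G_a$ in place of $\CK'$ this is the partial fraction expansion. The statement passes to central extensions and to inverse limits, so it holds for $\CK'$.

A based map $\IP^1\to\Gr$ lands in the big cell outside some finite set $S$. Conversely, a map $k$ as above extends over $S$ if and only if $\phi(k)\neq0$ at every $\mathfrak p\in S$. In that case $kv$ is a rational section of the pullback of $\mathcal L^{-1}$. Hence the product of the local values $\phi(k)$ is $(qQ^{-h})^n$, where $n$ is the degree.

Also $w(E)$ is the coefficient of $z_1^{-1}$ in $\chi(k)$ at infinity. The residue theorem gives $\psi(w(E))=\prod_{\mathfrak p}\psi_{\mathfrak p}(k)$. Both product formulas follow. Taking $S=\{\mathfrak p\}$, the finiteness statement follows from that of $\CB_n(\IF)$. \hfill$\Box$

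\subsection{The local factors}

Put $\zeta(m,j)=(q^mQ^j)^{\deg\mathfrak p}$. The roots of $\CK^s_0$ are the pairs $(-\alpha,m)$ with $\alpha>0$ and $m=s\hgt\alpha\in\IZ$.

\begin{prop}\label{wall}
With products taken over the roots $(-\alpha,m)$ of $\CK^s_0$ and of $\CK^1_0$ respectively,
\begin{align*}
Z_{\mathfrak p}(\CK^s_{\geq0})&=Z_{\mathfrak p}(\CK^s_{>0})\prod\frac{1-\zeta(m,\hgt\alpha-1)}{1-\zeta(m,\hgt\alpha)},\\
Z^\psi_{\mathfrak p}(\CK^1_{\geq0})&=Z_{\mathfrak p}(\CK^1_{>0})\prod\big(1-\zeta(m,\hgt\alpha-1)\big).
\end{align*}
\end{prop}

{\it Proof}. The sums will be written as integrals of a spherical vector on a finite dimensional group.

{\it Step 1. Passage to finite dimensions.} Let $M$ be the split simply connected semisimple group whose roots are the affine roots with $\deg_s=0$. Let $N\subset G((t))$ be the pro-unipotent group spanned by all roots with $\deg_s>0$. It is the pro-unipotent radical of a parahoric subgroup. The central extension splits uniquely over $M\ltimes N$, so $\phi$ is defined on this group.

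No root of $M$ has $m=0$. Hence $\CK^s_0$ is a maximal unipotent subgroup of $M$, and the opposite Borel subgroup $B_M$ maps to $G[t^{-1}]$. The group $\Gamma=N\cap G[t^{-1}]$ is finite dimensional and unipotent. Its roots are the $(\alpha,m)$ with $m\leq0$ and $\deg_s>0$. It fixes $v$, it is normalized by $B_M$, and multiplication $\CK^s_{>0}\times\Gamma\to N$ is an isomorphism.

Let $N'\subset N$ be spanned by the roots with $\deg_s>h$. This subgroup is normal in $M\ltimes N$, has finite codimension, and lies in $\CK^s_{>0}$. Put $\bar N=N/N'$ and
\[
\bar\phi(g)=\sum_{g'\in N'(\CO)\backslash N'(F)}\phi(g'g).
\]
For the moment all series are taken with coefficients in $[0,\infty]$. Then $\bar\phi$ is a function on $(M\ltimes\bar N)(F)$. It is left invariant under $\CO$-points and right invariant under $\Gamma(F)$. Moreover $\bar\phi(gb)=\bar\phi(g)\phi(b)$ for $b\in B_M(F)$.

{\it Step 2. A spherical vector.} Give $\CO$-points volume one and define
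\[
\Theta(g)=\int_{\bar N(F)/\Gamma(F)}\bar\phi(gg')\,dg',\qquad g\in M(F).
\]
The isomorphism $\CK^s_{>0}/N'\simeq\bar N/\Gamma$ preserves measures. Therefore
\[
Z_{\mathfrak p}(\CK^s_{>0})=\Theta(1),\qquad Z_{\mathfrak p}(\CK^s_{\geq0})=\int_{\CK^s_0(F)}\Theta(k)\,dk .
\]
Both have finite coefficients by Lemma \ref{euler}. Since $\chi$ is trivial on $\CK^1_{>0}$, for $s=1$ one also has
\[
Z^\psi_{\mathfrak p}(\CK^1_{\geq0})=\int_{\CK^1_0(F)}\Theta(k)\psi_{\mathfrak p}(k)\,dk .
\]
The simple roots of $\CK^1_0$ are the $(-\alpha_i,1)$, with $\alpha_i$ simple. Thus $\psi_{\mathfrak p}$ is a nondegenerate character of $\CK^1_0(F)$, with conductor $\CO$ on each simple root subgroup.

The function $\Theta$ is left $M(\CO)$-invariant. Since $M$ is semisimple, it acts on ${\rm Lie}\,\bar N$ with determinant one. The substitution $g'\mapsto bg'b^{-1}$ then gives
\[
\Theta(gb)=\Theta(g)\eta(b),\qquad \eta(b)=\phi(b)\,\big|\det({\rm Ad}_b|_{{\rm Lie}\,\Gamma})\big|,\qquad b\in B_M(F).
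\]
So $\Theta$ is a spherical vector in an unramified principal series of $M(F)$.

Let $\rho_M$ be half the sum of the roots of $\CK^s_0$. For each such root put $\zeta_\beta=Q_{\mathfrak p}^{\langle\rho_M,\beta^\vee\rangle}\eta(\beta^\vee(\varpi))$. The Gindikin-Karpelevich formula \cite[Thm. 3.1]{Ca} and the Casselman-Shalika formula \cite[Thm. 5.4]{CS} evaluate the two integrals as
\[
\Theta(1)\prod_\beta\frac{1-Q_{\mathfrak p}^{-1}\zeta_\beta}{1-\zeta_\beta},\qquad
\Theta(1)\prod_\beta(1-Q_{\mathfrak p}^{-1}\zeta_\beta).
\]
They are identities of formal series in the $\zeta_\beta$. It remains to prove that $\zeta_\beta=\zeta(m,\hgt\alpha)$ for $\beta=(-\alpha,m)$.

{\it Step 3. The parameters.} The level is one and $\fg$ is simply laced, so $\beta^\vee(\varpi)v=\varpi^{-m}v$. Hence
\[
\zeta_\beta=u^mQ_{\mathfrak p}^{\langle\rho_M-\sigma,\beta^\vee\rangle},
\]
where $\sigma$ is the sum of the roots of $\Gamma$.

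For small $\epsilon>0$ consider the positive systems of affine roots $\Sigma=\{\deg_\epsilon>0\}$ and $\Sigma'=\{\deg_{s-\epsilon}>0\}$. The first is the standard one, and its Weyl vector satisfies $\langle\hat\rho,\beta^\vee\rangle=mh-\hgt\alpha$. The roots of $\Gamma$ are those in $\Sigma'\setminus\Sigma$ together with the positive roots of $G$. Thus the Weyl vector of $\Sigma'$ is
\[
\hat\rho'=\hat\rho+\sum_{\gamma\in\Sigma'\setminus\Sigma}\gamma=\hat\rho+\sigma-2\rho .
\]
The function $\deg_s$ is nonnegative on $\Sigma'$, and it vanishes there exactly on the roots of $\CK^s_0$. So the simple roots of $\CK^s_0$ are simple in $\Sigma'$, which gives $\langle\hat\rho',\beta^\vee\rangle=\langle\rho_M,\beta^\vee\rangle$. It follows that
\[
\langle\rho_M-\sigma,\beta^\vee\rangle=\langle\hat\rho-2\rho,\beta^\vee\rangle=mh+\hgt\alpha .
\]
Since $u=(qQ^{-h})^{\deg\mathfrak p}$, this yields $\zeta_\beta=\zeta(m,\hgt\alpha)$. \hfill$\Box$

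\subsection{The Betti numbers}

{\it Proof of Theorem \ref{thmC}.} Let $s_1<\cdots<s_l=1$ be the fractions $m/j$ with $1\leq m\leq j\leq h-1$. Then $\CK^{s_1}_{\geq0}=\CK$ and $\CK^{s_{i+1}}_{\geq0}=\CK^{s_i}_{>0}$. Applying Proposition \ref{wall} at each $s_i$ gives
\[
\frac{Z^\psi_{\mathfrak p}(\CK^1_{\geq0})}{Z_{\mathfrak p}(\CK)}=\prod_{\alpha>0}\bigg[\big(1-\zeta(\hgt\alpha,\hgt\alpha)\big)\prod_{m=1}^{\hgt\alpha-1}\frac{1-\zeta(m,\hgt\alpha)}{1-\zeta(m,\hgt\alpha-1)}\bigg].
\]
By \cite{Ko}, the multiset of heights of positive roots is the union of the sets $\{1,\ldots,d_i-1\}$. For fixed $i$ and $m<d_i$ the factors telescope:
\[
(1-\zeta(m,m))\prod_{j=m+1}^{d_i-1}\frac{1-\zeta(m,j)}{1-\zeta(m,j-1)}=1-\zeta(m,d_i-1).
\]
The zeta function of $\IA^1$ gives $\prod_{\mathfrak p}(1-\zeta(m,d_i-1))=1-q^mQ^{d_i}$. Hence the second series in Lemma \ref{euler} is the first one multiplied by $\prod_i\prod_{m=1}^{d_i-1}(1-q^mQ^{d_i})$.

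The group $(t,1,1)$ preserves $\CB_n^+$ and permutes the nonzero fibers of $w$ transitively. Therefore
\[
\sum_{E\in\CB_n^+(\IF)}\psi(w(E))=|(\CB_n^+\cap w^{-1}(0))(\IF)|-|(\CB_n^+\cap w^{-1}(1))(\IF)|.
\]
After clearing powers of $Q$, each coefficient of $q$ thus gives a linear relation between point counts of varieties, valid over all finite fields of large characteristic. By Katz's theorem \cite{Ka}, the same relation holds for weight polynomials, with $L$ in place of $Q$. Thus
\[
\frac{\mathsf B_w}{\mathsf B}=\prod_{i=1}^\ell\prod_{m=1}^{d_i-1}(1-q^mL^{d_i}).
\]
Substitute this in Proposition \ref{reduce}. Only integral powers of $L$ occur, so odd cohomology vanishes, and the formula follows. \hfill$\Box$

\section{$W$-module structure}\label{Wsect}

\subsection{The integral $W$-algebra}

The vertex algebra $W_{R_0}(\fg)$ of \cite[App. B]{BFN} has generators $W^{(i)}$ of conformal weights $d_i$. It is free over $R_0$, with a basis of ordered monomials in the modes $W^{(i)}_{-m}$, $m\geq d_i$, applied to the vacuum. It has a second grading, in which $x,y$ have degree $2$ and every mode of $W^{(i)}$ has degree $2d_i$. So the generating series of this basis is the product in Theorem \ref{thmC}. The generic fiber $W_{R_0}(\fg)\otimes K_0$ is conformal and simple \cite{Ar}, \cite[Sect. 3]{CL}.

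The following is the integral form of the main theorem of \cite[Ch. 8]{BFN}; see also \cite[Sect. 8]{Na}.

\begin{theo}[Braverman, Finkelberg, Nakajima]\label{BFNthm}
The algebra $W_{R_0}(\fg)$ acts $H^*(B\bT)$-linearly on $\bigoplus_nH^*_{\bT,c}(\CU_n,\ic_n)$ and on $\bigoplus_nH^*_{\bT}(\CU_n,\ic_n)$, and the natural map between them is a homomorphism. The mode $W^{(i)}_m$ lowers $n$ by $m$ and raises the cohomological degree by $2d_i$. The first module is the universal Verma module, generated by its component $n=0$. The second is the contragredient of a universal Verma module.
\end{theo}

By $(U.4)$ both modules are free over $H^*(B\bT)$, and their base changes to $R_0$ are $\bM$ and $\bM^\vee$. Thus $\theta:\bM\to\bM^\vee$ is a homomorphism of $W_{R_0}(\fg)$-modules.

\subsection{The vacuum module}

\begin{lemm}\label{squeeze}
Suppose $\theta$ factors as $\bM\xrightarrow{f}\mathbf N\xrightarrow{g}\bM^\vee$ in bigraded $R_0$-modules, where $\mathbf N$ has the same dimension as $W_{R_0}(\fg)$ in every bidegree. Then $f$ is surjective, $g$ is injective, and ${\rm Im}(\theta)$ is isomorphic to the vacuum module.
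\end{lemm}

{\it Proof}. All $d_i\geq2$, so $\mathbf N$ vanishes for $n=1$, and so does $\theta$. Let $1\in\bM$ generate the component $n=0$. Over $K_0$ one then has $L_{-1}\theta(1)=\theta(L_{-1}1)=0$.

A vector annihilated by $L_{-1}$ is the image of the vacuum under a unique homomorphism from the vacuum module \cite{Li}. This gives a nonzero homomorphism
\[
W_{R_0}(\fg)\otimes K_0\to\bM^\vee\otimes K_0,
\]
which is injective by simplicity. The modes $W^{(i)}_m$ preserve $\bM$, so it restricts to a bigraded injection $W_{R_0}(\fg)\hookrightarrow{\rm Im}(\theta)$. In each bidegree this yields inequalities of finite dimensions
\[
\dim W_{R_0}(\fg)\leq\dim{\rm Im}(\theta)\leq\dim{\rm Im}(f)\leq\dim\mathbf N .
\]
By hypothesis all three are equalities. \hfill$\Box$

{\it Proof of Theorem \ref{thmB}.} By Theorem \ref{thmC} the nonequivariant cohomology is even. Hence the spectral sequence for equivariant cohomology degenerates, and $\bV$ is free with the same bigraded dimensions as $W_{R_0}(\fg)$. Apply Lemma \ref{squeeze} with $f=a$ and $g=cb$. It shows that $a$ is surjective and that ${\rm Ker}(a)={\rm Ker}(\theta)$, which is a submodule. It also shows that $\bV\simeq{\rm Im}(\theta)$ is the vacuum module. This proves $(i)$.

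By Verdier duality $\bV^\vee$ is also free, and its graded $R_0$-dual $(\bV^\vee)^*$ has the same bigraded dimensions as $\bV$. Poincar\'e duality identifies $\bM^\vee$ with $\bM^*$, and $\theta$ with the intersection form. So $\theta$ equals its transpose, up to sign, and it factors through $c^*:\bM\to(\bV^\vee)^*$. Lemma \ref{squeeze} shows that $c^*$ is surjective. Therefore
\begin{equation}\label{split}
c:\bV^\vee\to\bM^\vee\ \text{ is a split injection of $R_0$-modules.}
\end{equation}

Now specialize at a point with $xy\neq0$. The map $a$ stays surjective and $c$ stays injective, so the images of $b$ and $\theta$ are the same quotient of the vacuum module. By Theorem \ref{BFNthm}, the fiber of $\bM$ is generated by $1$, and every nonzero submodule of the fiber of $\bM^\vee$ contains $\theta(1)$. Hence the image of $\theta$ is simple. This proves $(ii)$. \hfill$\Box$

\section{Hilbert schemes and Hecke transformations}\label{hilbsect}

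In this section $G=SL_r$ and $e=-A_r$. The action of $\bT_0$ is then the one used in \cite{CCDS}. Let $\CM(r,n)$ be the moduli space of stable ADHM data, or of rank $r$ framed torsion free sheaves, and let $\pi:\CM(r,n)\to\CU_n$ be the natural projective map. By \eqref{transition}, $w\circ\pi=-\Tr(A_rJI)$. Forgetting $B_3$ is a closed embedding $\CQ(r,n)\subset\CM(r,n)$ \cite[Prop. 3.8]{CCDS}.

\subsection{Dimensional reduction}

\begin{lemm}\label{dimred}
Under this embedding, $\varphi$ is equivariantly isomorphic to $\varphi_{w\circ\pi}\IC[2rn]$.
\end{lemm}

{\it Proof}. Let $\mathcal N$ be the smooth moduli space of cyclic tuples $(B_1,B_2,I,J)$ with no relation imposed. Let $p:\mathcal E\to\mathcal N$ be the rank $n^2$ vector bundle with fiber coordinate $B_3$. By \cite[Lemma 3.2]{CCDS}, $\mathcal E$ is an open neighborhood of the critical locus of $\mathcal W$.

The section $\nu=[B_1,B_2]+IJ$ vanishes transversally along $\CM(r,n)$, and $\mathcal W=w\circ\pi\circ p$ on $p^{-1}(\CM(r,n))$. Restriction to this subvariety gives an equivariant map
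\[
p_!\varphi_{\mathcal W}\IC[2n^2+2rn]\to\varphi_{w\circ\pi}\IC[2rn].
\]
Choose local analytic coordinates $(m,\nu)$ on $\mathcal N$, with $m\in\CM(r,n)$. A translation of $B_3$ brings $\mathcal W$ to the form $w(\pi(m))+\Tr(B_3\nu)$. By the Thom-Sebastiani theorem it suffices to treat the quadratic form $\Tr(B_3\nu)$. For this form the map is the standard dimensional reduction isomorphism. \hfill$\Box$

As sets, $\pi^{-1}(S^n\IA^2)$ is the locus $J=0$, and $\pi^{-1}(o)$ is its subset where $B_1,B_2$ are nilpotent. Their intersections with $\CQ(r,n)$ are $Hilb(r,n)$ and $Hilb_0(r,n)$. Put $\mathcal P_n=\pi_*\IC[2rn]$. Since $\pi$ is proper, Lemma \ref{dimred} gives
\begin{equation}\label{three}
\Hvan(Z)=H^*_{\bT_0}(Z',i_{Z'}^!\varphi_w\mathcal P_n),
\end{equation}
where $Z'=\{o\},\ S^n\IA^2,\ \CU_n$ for $Z=Hilb_0(r,n),\ Hilb(r,n),\ \CQ(r,n)$ respectively.

\subsection{The Heisenberg factor}

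For a partition $\nu=(1^{\nu_1}2^{\nu_2}\cdots)$ of length $l(\nu)$ put $S^\nu=\prod_jS^{\nu_j}\IA^2$. Let $\sigma_\nu:\CU_m\times S^\nu\to\CU_{m+|\nu|}$ be the finite map which adds the corresponding cycle. By \cite{Ba} and \cite[Ch. 3]{BFN},
\begin{equation}\label{decomp}
\mathcal P_n\simeq\bigoplus_{m+|\nu|=n}\sigma_{\nu*}\big(\ic_m\boxtimes\IC_{S^\nu}[2l(\nu)]\big).
\end{equation}
Consequently
\[
\bigoplus_nH^*_{\bT_0,c}(\CU_n,\mathcal P_n)=\bM\otimes_{R_0}\mathbf F,\qquad
\mathbf F=\bigoplus_\nu H^*_{\bT_0,c}(S^\nu)[2l(\nu)].
\]
According to the same references, Baranovsky's operators $b_j$ for the class of the origin act on the second factor. They make $\mathbf F=R_0[b_{-1},b_{-2},\ldots]$ the vacuum module of the Heisenberg algebra $[b_i,b_j]=-rxy\,i\,\delta_{i,-j}$, after normalizing signs. The algebra $W_{R_0}(\mathfrak{gl}_r)$ is the tensor product of $W_{R_0}(\mathfrak{sl}_r)$ with this Heisenberg vertex algebra, and it acts factorwise on $\bM\otimes\mathbf F$.

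\subsection{Proof of Theorem \ref{thmA}}

$(i)$ The isomorphism in the statement follows from \eqref{three} and \eqref{contraction}. The function $w\circ\sigma_\nu$ is the pullback of $w$ from $\CU_m$. Hence \eqref{decomp} identifies the analogue of \eqref{chain} for the sheaves $\mathcal P_n$ with
\begin{equation}\label{chainA}
\bM\otimes\mathbf F\to\bV\otimes\mathbf F\to\bV^\vee\otimes\mathbf F\to\bM^\vee\otimes\mathbf F .
\end{equation}
The second term is $\bigoplus_n\Hvan(Hilb_0(r,n))$, so the claim follows from Theorem \ref{thmB}.$i$.

$(ii)$ By \eqref{three}, the cone of the map is the equivariant cohomology of a constructible complex on $S^n\IA^2\setminus\{o\}$. The Lie algebra of the stabilizer of any point of this set lies in $\{xy=0\}$. By the localization theorem the cone vanishes after inverting $xy$.

$(iii)$ Let $\mathcal A_c\subset\CM(r,n)\times\CM(r,n+1)$ parametrize inclusions of sheaves with quotient of length one at the origin. It is smooth, since the full Hecke correspondence is smooth and is $\mathcal A_c\times\IA^2$ by translation. Both projections $p_1,p_2$ are proper \cite[Prop. 3.1]{SV}. If $\tau$ is the tautological line bundle, the Hecke operators of \cite{SV,CCDS} are
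\[
(xy)^{-1}p_{2*}\big(c_1(\tau)^l\,p_1^*(\cdot)\big),\qquad (xy)^{-1}p_{1*}\big(c_1(\tau)^l\,p_2^*(\cdot)\big),
\]
together with multiplication by tautological classes.

Embed $\CU_n$ in $\CU_{n+1}$ by adding the origin. This embedding is compatible with $w$ and with the three subsets $Z'$, and $\pi p_1=\pi p_2$. So, apart from the factor $(xy)^{-1}$, the operators come from morphisms between shifts of $\mathcal P_n$ and $\mathcal P_{n+1}$ in the equivariant derived category of $\CU_{n+1}$. They therefore act on the spaces \eqref{three} and commute with all the natural maps.

The map $b$ is an injection of free modules of equal rank for each $n$. Together with $(ii)$, this shows that the three spaces agree over $K_0$. By \eqref{split} and \eqref{chainA} they embed in $\bigoplus_nH^*_{\bT_0}(\CM(r,n))\otimes K_0$. The relations of $\mathbf{SH}^{(r)}_{K_0}$ hold on this larger space. Indeed, they hold for generic framing parameters by \cite[Thm. 3.2]{SV}, and both the operators and the relations are polynomial in these parameters. Hence they hold on the three spaces as well.

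Finally, $\iota^!\to\varphi_w$ induces a map $H^{\bT_0}(Hilb(r,n))\to\Hvan(Hilb(r,n))$. Its composition with the above embedding is the pushforward to $\CM(r,n)$. By \cite{CCDS}, this pushforward is injective over $K_0$, and $\bV^{(r)}_{K_0}$ has the vacuum character. By $(i)$ and $(ii)$ the map is thus an isomorphism over $K_0$. It respects the Hecke operators, since those of \cite{CCDS} are defined by restriction from $\CM(r,n)$. \hfill$\Box$

\end{document}
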